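\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pf}[1]{\medskip\noindent{\bf\textit{#1:}}}

\theoremstyle{plain}
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{lema}[defi]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[]{Stochastic Homogenization without Convexity for Nonlocal Hamilton-Jacobi Equations of Order One.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hamilton-Jacobi equations with a nonlocal diffusion of order one, such as the half-Laplacian, in stationary ergodic media. We prove almost sure homogenization in every dimension, with no convexity of the Hamiltonian and no mixing condition. The result covers superlinear coercive Hamiltonians, Lipschitz noncoercive ones, and media which depend on time. The analogous statement is known to be false for first-order and for viscous equations, and we check that it fails for diffusions of any order less than one. The proof combines a linearization argument from the Dirichlet problem with dominating gradient terms and an entropy inequality, which provides barriers with small gradient for arbitrary compact sets of small measure.
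\end{abstract}

\maketitle

\section{Introduction.}

The subject of this paper is the behavior, as $\e\to0$, of the solution $u^\e$ of the Cauchy problem
\begin{equation}\tag{CP$_\e$}\label{CP}
\left\{\begin{array}{rll}
\partial_t u-a\big(\tfrac x\e,\tfrac t\e,\omega\big)\I u+H\big(\tfrac x\e,\tfrac t\e,Du,\omega\big)&=0&\mbox{in }\R^n\times(0,+\infty),\\[1mm]
u(\cdot,0)&=u_0&\mbox{in }\R^n.
\end{array}\right.
\end{equation}
The datum $u_0$ is bounded and uniformly continuous. The coefficient $a>0$ and the Hamiltonian $H$ are stationary ergodic random fields. The diffusion is the \textsl{operator of order one}
\begin{equation}\label{op}
\I u(x,t)=\frac12\int_{\R^n}[u(x+y,t)+u(x-y,t)-2u(x,t)]\,\frac{K(y)}{|y|^{n+1}}\,dy,
\end{equation}
where $K$ is even, homogeneous of degree zero, and lies between two positive constants. A suitable constant $K$ gives $\I=-(-\Delta)^{1/2}$.

The operator $\I$ scales like the gradient, so the two terms interact at every scale between $\e$ and $1$. In periodic media, homogenization was proved by Bardi, Cesaroni and Topp~\cite{BCT} for coercive Hamiltonians and by Ciomaga, Ghilli and Topp~\cite{CGT} for Bellman equations; see~\cite{CRT} for recent rates of convergence. Our aim is to treat random media. As far as we know, this problem has remained open even for convex $H$. The closest results are those of Schwab~\cite{Sch}, on nonlocal elliptic equations without gradient terms, and of Jing and Zhang~\cite{JZ}, on Bellman equations whose nonlocal term vanishes in the limit.

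Two local theories suggest opposite answers. The first concerns Hamilton-Jacobi equations. Convex ones homogenize, both in the first-order case~\cite{So,RT} and in the viscous case~\cite{LS,KRV}. Without convexity this is false: counterexamples are due to Ziliotto~\cite{Zi} and Feldman and Souganidis~\cite{FS}, and, for viscous equations, to Feldman, Fermanian and Ziliotto~\cite{FFZ}. Positive nonconvex results therefore need extra hypotheses, such as $n=1$~\cite{ATY}, or homogeneity in the gradient together with a finite range of dependence~\cite{AC}. The counterexamples use long channels which occupy very little volume but dictate the value of the solution.

The second theory concerns uniformly elliptic equations. Caffarelli, Souganidis and Wang~\cite{CSW} showed that these homogenize without convexity, because the Alexandrov-Bakelman-Pucci estimate makes sets of small measure negligible. Schwab's theorem relies in the same way on the nonlocal estimate of~\cite{GS}. That estimate does not cover a gradient term which is as strong as the diffusion, or stronger.

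We prove that~\eqref{CP} behaves as in the second theory. It homogenizes almost surely, with no convexity, smallness or mixing assumption, for coercive Hamiltonians of any power growth and for Lipschitz Hamiltonians. The medium may depend on time when $a\equiv1$. Order one is the lowest order for which such a statement holds.

One of our tools comes from the study by Barles and Topp~\cite{BT} of the nonlocal Dirichlet problem with dominating gradient terms. There, an exterior condition is kept when the mass of the kernel on the exterior set beats the gradient term at a contact point~\cite[Lemma 4.2]{BT}. Comparison is reduced to a linearized inequality for $\mu u-v$, in which superlinear growth pays for errors in the gradient~\cite[Lemma 6.1]{BT}. We use the second argument, and one step of our proof resembles the first, with a random set in the role of the exterior. This is the set on which all compactly supported nonpositive supersolutions vanish. It is a version of the contact set of~\cite{CSW}, from which we also take the alternative between positive and zero density.

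If the set has positive density, the jumps impose the Dirichlet condition on it. If it has zero density, we have to show that the condition can be ignored, however strong the gradient term is. This is the main new step. For any compact set of small measure we construct a function with \textsl{arbitrarily small gradient} on which $\partial_t-\I$ is at least one half over that set and almost nonnegative elsewhere. The linearization allows us to add this function to a supersolution for which no gradient bound is known.

\medskip\noindent
{\bf Organization of the Paper:} Section~\ref{secnot} fixes the notion of solution, and Section~\ref{secmain} contains the assumptions and the results. Linearization and comparison are treated in Section~\ref{seclin}. The barriers are built in Section~\ref{secbar} and the effective equation in Section~\ref{seceff}. The proofs of the homogenization results are completed in Section~\ref{secproof}.

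\section{Basic Notation and Notion of Solution.}\label{secnot}

We write $z=(x,t)\in\R^{n+1}$, $\nabla=(D,\partial_t)$, $e=(0,1)\in\R^n\times\R$ and $Q_T=\R^n\times(0,T)$. The open ball of $\R^{n+1}$ with center $z$ and radius $r$ is $B_r(z)$, and $B_r=B_r(0)$. The integral~\eqref{op} restricted to $|y|>r$ is denoted by $\I^ru$. We set $\LL=\partial_t-\I$ and $\T=\R^{n+1}/\Z^{n+1}$. Upper and lower semicontinuity are abbreviated to usc and lsc.

A \textsl{test function} is a $C^1$ function whose second derivatives in $x$ exist and are continuous. Suppose that $u$ is bounded and usc, and that a test function touches it locally from above at $z$. Then the positive part of the integrand in~\eqref{op} is integrable. Thus $\I u(z)\in[-\infty,+\infty)$ is well defined and is the limit of $\I^ru(z)$ as $r\to0$.

\begin{defi}\label{defsol}
Let $F$ be continuous. A bounded usc function $u$ satisfies $F(z,\nabla u)-\I u\le g$ at the point $z$ if
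$$F(z,\nabla\psi(z))-\I u(z)\le g(z)$$
for every test function $\psi$ touching $u$ locally from above at $z$. The reverse inequality is defined for bounded lsc functions, with test functions touching from below.
\end{defi}

This is the usual notion of viscosity solution; see~\cite{BI} and~\cite[Lemma 3.3]{CS}. It is stable under half-relaxed limits when $F$ converges locally uniformly. To check an inequality in $Q_T$, it suffices to consider global extrema of $u-\phi$ with $\phi\in C^2_b$, and to use $\I\phi$ in place of $\I u$. Solutions of Cauchy problems are understood to be continuous, and bounded on each $Q_T$.

\section{Assumptions and Main Results.}\label{secmain}

The constant $C_0\ge1$ below does not depend on $\omega$, which we usually omit from the notation. On the diffusion we assume

\medskip\noindent
(A0) \textsl{$K$ is measurable, even and homogeneous of degree zero, and
$$C_0^{-1}\le K\le C_0,\qquad C_0^{-1}\le a\le C_0,\qquad |a(z)-a(z')|\le C_0|z-z'|.$$}

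\subsection{Hamiltonians and Examples.}
The basic condition on $H$ is

\medskip\noindent
(A1) \textsl{There is $m\ge1$ such that $|H(z,0)|\le C_0$ and
\begin{align*}
|H(z,p)-H(z,q)|&\le C_0(1+|p|+|q|)^{m-1}|p-q|,\\
|H(z,p)-H(z',p)|&\le C_0(1+|p|)^m|z-z'|.
\end{align*}}

\noindent
$\bullet$ \textsl{Lipschitz Hamiltonians:} If $m=1$, nothing else is required. This includes Isaacs Hamiltonians with bounded Lipschitz data. It also includes $b(z)\cdot p$ and $|p|+b(z)\cdot p$, with no condition on the size or the divergence of the bounded Lipschitz field $b$.

\medskip\noindent
$\bullet$ \textsl{Coercive Hamiltonians:} If $m>1$, we add a form of condition (A1-b) of~\cite{BT}:

\medskip\noindent
(A2) \textsl{If $m>1$, then for all $\mu\in[1/2,1]$, $z$ and $p$,
$$\mu H(z,p)-H(z,\mu p)\ge(1-\mu)\big(C_0^{-1}|p|^m-C_0\big).$$}

\noindent
This restricts $H$ only for large $|p|$. For example, it holds for $c(z)|p|^m+H_1(z,p)$, where $c$ is bounded and Lipschitz, $\inf c>0$, and $H_1$ is any Lipschitz Hamiltonian.

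\subsection{The Random Medium and Main Results.}
Let $(\Omega,\mathcal F,\PP)$ be a probability space. We assume

\medskip\noindent
(E) \textsl{$(\theta_z)_{z\in\R^{n+1}}$ is a jointly measurable, measure preserving, ergodic action on $\Omega$. The fields $a$ and $H$ are measurable in $\omega$, and
$$a(z+z',\omega)=a(z,\theta_{z'}\omega),\qquad H(z+z',p,\omega)=H(z,p,\theta_{z'}\omega).$$}

\noindent
We use the ergodic theorem in the following form~\cite[Theorem 7.2]{JKO}. If $f$ is bounded and measurable on $\Omega$, then almost surely
\begin{equation}\label{erg}
f(\theta_{z/\e}\omega)\rightharpoonup\E f\quad\mbox{weakly-$*$ in }L^\infty(\R^{n+1}),\mbox{ as }\e\to0.
\end{equation}
We consider two kinds of media.

\medskip\noindent
(S) \textsl{Static media: $a$ and $H$ do not depend on $t$.}

\smallskip\noindent
(D) \textsl{Dynamic media: $a\equiv1$, and $H$ may depend on $t$.}

\medskip\noindent
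A medium which is stationary and ergodic in space fits into (S) by letting time translations act trivially.

\begin{teo}\label{main}{\bf (Homogenization)}
Assume (A0)-(A2), (E), and either (S) or (D). There exist a deterministic, locally Lipschitz function $\bar H:\R^n\times\R\to\R$, with
$$C_0^{-1}h\le\bar H(p,\ell)-\bar H(p,\ell+h)\le C_0h\quad\mbox{for }h\ge0,$$
and a set $\Omega_0$ of full probability, such that the following holds. For every $\omega\in\Omega_0$ and every bounded, uniformly continuous $u_0$, the solution $u^\e$ of~\eqref{CP} converges, locally uniformly in $\R^n\times[0,+\infty)$, to the unique solution of
\begin{equation}\label{eff}
\partial_tu+\bar H(Du,\I u)=0\quad\mbox{in }\R^n\times(0,+\infty),\qquad u(\cdot,0)=u_0.
\end{equation}
If $a\equiv1$, then $\bar H(p,\ell)=\bar H(p,0)-\ell$.
\end{teo}

Equation~\eqref{eff} falls under Definition~\ref{defsol} once it is solved for $\I u$. The next result is deterministic and replaces the Alexandrov-Bakelman-Pucci estimate.

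\begin{teo}\label{barrier}{\bf (Barriers with Small Gradient)}
For each $\eta>0$ there is $\sigma=\sigma(\eta,n,C_0)>0$ with the following property. For every compact $E\subset\T$ with $|E|<\sigma$, there is $V\in C^\infty(\T)$ such that
$$|V|+|DV|\le\eta,\qquad\partial_tV-\I V\ge\one_E-\eta.$$
If $E$ is invariant under time translations, $V$ can be chosen independent of $t$.
\end{teo}

We also record what happens for other orders. Part (i) below is elementary, and part (ii) is a consequence of Ziliotto's example.

\begin{prop}\label{orders}{\bf (Other Orders)}
Let $a\equiv1$ and replace $\I$ by $-(-\Delta)^{\alpha/2}$.

\noindent
{\bf (i)} If $1<\alpha<2$ and (A1), (A2), (E) hold, then the conclusion of Theorem~\ref{main} is true with $\bar H(p,\ell)=\E H(0,p)-\ell$.

\noindent
{\bf (ii)} If $0<\alpha<1$ and $n=2$, there is a static medium satisfying (E) and (A1) with $m=1$ such that, for $u_0=0$, almost surely $u^\e(0,t)$ has no limit for all small $t>0$.
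\end{prop}

\section{Linearization and Comparison.}\label{seclin}

For $P=(p,\tau)\in\R^n\times\R$ we put
$$G(z,P)=\frac{\tau+H(z,p)}{a(z)},\qquad G_\e(z,P)=G(z/\e,P).$$
The equation in~\eqref{CP} then reads $G_\e(z,\nabla u)-\I u=0$. From now on, to each $\delta\in(0,1/2]$ we associate
$$\mu=1-\delta\ \mbox{ if }m>1,\qquad\mu=1\ \mbox{ if }m=1.$$

We call a continuous function $F(z,P)$ \textsl{admissible} if it has the two properties below.

\medskip\noindent
(G1) \textsl{$C_0^{-1}h\le F(z,P+he)-F(z,P)\le C_0h$ for all $h\ge0$.}

\smallskip\noindent
(G2) \textsl{There are $\e>0$ and constants $C_L$, $L\ge1$, such that
$$\mu F(z,P)\ge F(z',\mu P+R)-C_L\delta$$
whenever $\delta\in(0,1/2]$, $|R|\le L\delta$ and $|z-z'|(1+|P|)\le\e\delta$.}

\begin{lema}\label{adm}
The function $G_\e$ is admissible, with constants $C_L$ independent of $\e$ and $\omega$.
\end{lema}

\pf{Proof} We may take $\e=1$, and (G1) is clear. For $R,z,z'$ as in (G2), assumptions (A0) and (A1) give
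$$|G(z',\mu P+R)-G(z,\mu P)|\le C'_L\,\delta\,(1+|p|)^{m-1}.$$
This settles the case $m=1$. If $m>1$, (A2) gives
$$\mu G(z,P)-G(z,\mu P)\ge\delta\,(C_0^{-2}|p|^m-C_0^2),$$
and we conclude because $C'_L(1+|p|)^{m-1}-C_0^{-2}|p|^m$ is bounded above. \qed

\medskip
For $h\in\R$ let $\iota_F(h)=\inf_{z,P}\{F(z,P+he)-F(z,P)\}$. The next lemma is our version of~\cite[Lemma 6.1]{BT}.

\begin{lema}\label{lin}
Let $F$ be admissible, $O\subset Q_T$ open, $g$ bounded and lsc, and $P\in\R^{n+1}$. Let $u$ be usc and $v$ be lsc, both bounded in $Q_T$, with
$$F(z,\nabla u)-\I u\le0,\qquad F(z,P+\nabla v)-\I v\ge g\qquad\mbox{in }O.$$
Suppose that a test function $\psi$ touches $W=\mu u-v$ locally from above at $\bar z\in O$, and that $|\nabla\psi(\bar z)-P-he|<L\delta$ for some $h\in\R$. Then
$$\iota_F(h)+g(\bar z)\le\I W(\bar z)+C_L\delta.$$
\end{lema}

\pf{Proof} Adding $|z-\bar z|^4$ to $\psi$, we may assume that the maximum of $W-\psi$ is strict in a closed ball $B\subset O$ centered at $\bar z$. Let $(z_\gamma,z'_\gamma)$ maximize
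$$\mu u(z)-v(z')-\psi(z)-\gamma^{-1}|z-z'|^2$$
over $B\times B$. As usual~\cite{CIL}, when $\gamma\to0$ both points tend to $\bar z$, and
$$\gamma^{-1}|z_\gamma-z'_\gamma|^2\to0,\qquad u(z_\gamma)\to u(\bar z),\qquad v(z'_\gamma)\to v(\bar z).$$
Put $S=2\gamma^{-1}(z_\gamma-z'_\gamma)$ and $P'=\mu^{-1}(\nabla\psi(z_\gamma)+S)$. The viscosity inequalities are
$$F(z_\gamma,P')\le\I u(z_\gamma),\qquad F(z'_\gamma,P+S)\ge\I v(z'_\gamma)+g(z'_\gamma).$$
In particular, both integrals are finite.

For small $\gamma$ we have $P+S+he=\mu P'+R$ with $|R|\le L\delta$. Moreover, $|z_\gamma-z'_\gamma|(1+|P'|)\to0$. Hence (G2) yields
$$\mu F(z_\gamma,P')\ge F(z'_\gamma,P+S)+\iota_F(h)-C_L\delta.$$
Now fix a small $r>0$. Shifting both points by $(\pm y,0)$ with $|y|\le r$ and using their maximality, we bound the integrals over $|y|\le r$ by that of $\psi$. This gives
$$\iota_F(h)+g(z'_\gamma)-C_L\delta\le\mu\I u(z_\gamma)-\I v(z'_\gamma)\le C_\psi r+\mu\I^ru(z_\gamma)-\I^rv(z'_\gamma).$$
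By Fatou's lemma, the upper limit of the right-hand side as $\gamma\to0$ is at most $C_\psi r+\I^rW(\bar z)$. Since $g$ is lsc, the result follows by letting $r\to0$. \qed

\begin{prop}\label{comp}
Let $F$ be admissible. Let $u$ be an usc subsolution and $v$ a lsc supersolution of $F(z,\nabla u)-\I u=0$ in $Q_T$, both bounded in $\R^n\times[0,T)$. If $u\le v$ at $t=0$, then $u\le v$ in $Q_T$.
\end{prop}

\pf{Proof} Otherwise $u-v-\beta/(T-t)$ is positive at some point, for some $\beta>0$. Take $\delta$ small. By dilating a fixed function, we find a nonnegative $\chi\in C_b^2(\R^n)$ which vanishes at the space coordinate of that point, exceeds $\|u\|_\infty+\|v\|_\infty$ outside a compact set, and satisfies $|D\chi|+|\I\chi|<\delta$.

Then $\mu u-v-\beta/(T-t)-\chi$ attains a positive maximum at some $\bar z=(\bar x,\bar t)$. We have $\bar t>0$ as soon as $\delta\|u\|_\infty<\beta/T$. Lemma~\ref{lin}, with $P=0$, $g=0$, $L=1$ and $h=\beta/(T-\bar t)^2$, gives
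$$C_0^{-1}\beta T^{-2}\le(1+C_L)\delta.$$
This is false for small $\delta$. \qed

\medskip
Given $\delta>0$, choose $u_0^\delta\in C_b^2(\R^n)$ with $|u_0-u_0^\delta|\le\delta$. For a large constant $M_\delta$, independent of $\e$ and $\omega$, the functions $u_0^\delta\pm(\delta+M_\delta t)$ are classical super and subsolutions of~\eqref{CP}. Proposition~\ref{comp} and Perron's method (see~\cite{AT}) therefore provide a unique solution $u^\e$, and
\begin{equation}\label{init}
|u^\e(x,t)-u_0(x)|\le2\delta+M_\delta t.
\end{equation}

\section{Barriers for Sets of Small Measure.}\label{secbar}

Let $\Lambda=(-\Delta_x)^{1/2}$. By (A0) there is $\lambda=\lambda(n,C_0)>0$ such that $\I=-\lambda\Lambda+\I'$, where $\I'$ has the form~\eqref{op} with a nonnegative kernel.

\subsection{An Entropy Inequality.}
The following lemma says that a drift with bounded energy cannot concentrate the invariant density. Its proof is a Littlewood-Paley argument with harmonic extensions, in the spirit of bilinear embeddings such as those of~\cite{PV}. For $n=1$, the statement is a relative of the classical $L\log L$ theorems on conjugate functions.

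\begin{lema}\label{entropy}
Let $\rho>0$ and $J$ be smooth on $\T$, with $J$ taking values in $\R^n$. Assume that $\int_\T\rho=1$ and
\begin{equation}\label{FP}
-\partial_t\rho-\I\rho+{\rm div}_xJ=0.
\end{equation}
Then
$$\int_\T\rho\log\rho\le\frac{n}{2\lambda^2}\int_\T\frac{|J|^2}{\rho}.$$
\end{lema}

\pf{Proof} Integrating~\eqref{FP} in $x$ shows that $\rho(\cdot,t)$ has mean $1$ for every $t$. We extend $\rho$ and $J$ to $s\ge0$ by applying $e^{-s\Lambda}$, and keep the same names. The extensions are harmonic in $(x,s)$ and satisfy~\eqref{FP} for each $s$. Also $\rho\ge\min_\T\rho(\cdot,s=0)>0$ and $\partial_s\rho=-\Lambda\rho$. As $s\to\infty$, $\rho$ tends to $1$ and all derivatives in $(x,s)$ decay exponentially.

Put $b=J/\rho$, $\nabla'=(D,\partial_s)$ and
$$S(s)=\int_\T\rho\log\rho,\qquad Y(s)=\int_\T\frac{|J|^2}\rho,\qquad N(s)=\int_\T b\cdot D\rho.$$
Harmonicity gives
$$\Delta_{x,s}(\rho\log\rho)=\frac{|\nabla'\rho|^2}{\rho},\qquad\Delta_{x,s}\frac{|J|^2}{\rho}=2\rho|\nabla'b|^2.$$
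We multiply by $s$ and integrate. Since $S(\infty)=0$ and $Y(\infty)\ge0$, we obtain
\begin{equation}\label{LP}
\int_0^\infty\!s\int_\T\frac{|\nabla'\rho|^2}\rho\,ds=S(0),\qquad\int_0^\infty\!s\int_\T\rho|\nabla'b|^2\,ds\le\frac{Y(0)}2.
\end{equation}

Next we multiply~\eqref{FP} by $\log\rho$ and integrate over $\T$. The time derivative disappears by periodicity. By the symmetry of the kernel, $\int_\T\log\rho\;\I'\rho\le0$. Hence
$$-\lambda S'(s)\le N(s).$$
On the other hand, an integration by parts in $x$ gives
$$N'(s)=\int_\T\big(\partial_sb\cdot D\rho-\partial_s\rho\;{\rm div}_xb\big),\qquad\mbox{so}\quad|N'(s)|\le\sqrt n\int_\T|\nabla'b|\,|\nabla'\rho|.$$
By the Cauchy-Schwarz inequality and~\eqref{LP},
$$\lambda S(0)\le\int_0^\infty N\,ds=-\int_0^\infty sN'\,ds\le\Big(\frac n2\,Y(0)\,S(0)\Big)^{1/2},$$
which is the claim. \qed

\subsection{Construction of the Barriers.}
By duality, Lemma~\ref{entropy} produces supersolutions of an equation with a dominating gradient term. Minimax formulas of this kind are familiar in convex homogenization; see~\cite{KRV}.

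\begin{lema}\label{dual}
Let $f\in C(\T)$, $M>0$ and $\kappa=2nM/\lambda^2$. Then
$$\inf_{U\in C^\infty(\T)}\ \max_\T\big(f+M|DU|^2-\LL U\big)\le\frac1\kappa\log\int_\T e^{\kappa f}.$$
\end{lema}

\pf{Proof} The quantity $\int(f+M|DU|^2-\LL U)\,d\rho$ is convex in $U$. It is affine and weakly continuous in $\rho$, which ranges over the compact convex set of probability measures on $\T$. By the minimax theorem~\cite{Fan}, the left-hand side of the statement equals
$$\sup_\rho\Big\{\int f\,d\rho-\Gamma(\rho)\Big\},\qquad\Gamma(\rho)=\sup_U\int\big(\LL U-M|DU|^2\big)\,d\rho.$$

Fix $\rho$ with $\Gamma=\Gamma(\rho)<\infty$. Replacing $U$ by its multiples, we get
$$\Big|\int\LL U\,d\rho\Big|\le2\sqrt{M\Gamma}\,\|DU\|_{L^2(\rho)}.$$
So there is a vector field $b$ with $\int|b|^2d\rho\le4M\Gamma$ and $\int\LL U\,d\rho=\int b\cdot DU\,d\rho$ for all $U$. In other words, $\rho$ and $J=b\rho$ solve~\eqref{FP} in the sense of distributions.

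Let $\rho_j,J_j$ be their convolutions with the heat kernel of $\T$ at time $1/j$. These are smooth, they solve~\eqref{FP}, and $\rho_j>0$. By the Cauchy-Schwarz inequality, $\int|J_j|^2/\rho_j\le4M\Gamma$. Lemma~\ref{entropy} gives $\int\rho_j\log\rho_j\le\kappa\Gamma$. By Jensen's inequality,
$$\kappa\int f\rho_j\le\int\rho_j\log\rho_j+\log\int e^{\kappa f}\le\kappa\Gamma+\log\int e^{\kappa f}.$$
It remains to let $j\to\infty$. \qed

\pf{Proof of Theorem~\ref{barrier}} Take $M=\eta^{-2}$, $\kappa$ as in Lemma~\ref{dual}, and $\sigma=\kappa\eta e^{-\kappa}$. Since $E$ is compact, there is a continuous $f:\T\to[0,1]$ which equals $1$ near $E$ and satisfies $|\{f>0\}|<\sigma$. Then $\kappa^{-1}\log\int e^{\kappa f}<\eta$. By Lemma~\ref{dual}, there is a smooth periodic $U$ with
\begin{equation}\label{U}
\LL U\ge f+\eta^{-2}|DU|^2-\eta.
\end{equation}
We now use the gradient term to truncate the slope. Define
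$$W(x,t)=\min_{y\in\R^n}\{U(x+y,t)+\eta|y|\}.$$
This function is periodic and Lipschitz, with $|DW|\le\eta$.

Let $(x,t)$ be a point of differentiability of $W$ and let $y$ be a minimizer. The function $\tilde U=U(\cdot+y,\cdot)+\eta|y|$ lies above $W$ and agrees with it at $(x,t)$. If $y=0$, then~\eqref{U} gives $\LL\tilde U(x,t)\ge f(x,t)-\eta$. If $y\ne0$, minimality gives $|DU(x+y,t)|=\eta$, and~\eqref{U} gives
$$\LL\tilde U(x,t)\ge1-\eta\ge f(x,t)-\eta.$$
In both cases, for every $r>0$,
$$\partial_tW-\I^rW\ge\partial_t\tilde U-\I^r\tilde U\ge f-\eta-C_Ur\quad\mbox{at }(x,t).$$
The resulting inequality for $W$ holds almost everywhere. We convolve it with a mollifier whose support is so small that the convolution of $f$ still equals $1$ on $E$. Letting $r\to0$, we see that the mollification $V$ of $W$ satisfies $|DV|\le\eta$ and $\LL V\ge\one_E-\eta$.

The spatial mean of $V$ is periodic in $t$ and has derivative at least $-\eta$, so its oscillation is at most $\eta$. After subtracting a constant, $|V|\le(1+\sqrt n)\eta$. Replacing $\eta$ by $\eta/(2+\sqrt n)$ gives the statement. If $E$ is invariant under time translations, we average $V$ over $t$. \qed

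\section{The Effective Equation.}\label{seceff}

\subsection{Definition of the Effective Operator.}

\begin{defi}\label{pocket}
Let $P\in\R^{n+1}$ and $\ell\in\R$. A $(P,\ell)$-pocket is a bounded lsc function $w\le0$ on $\R^{n+1}$, with compact support, such that
$$G(z,P+\nabla w)-\I w\ge\ell\quad\mbox{at every point where }w<0.$$
We speak of a $(P,\ell)$-pocket at scale $\e$ when $G$ is replaced by $G_\e$.
\end{defi}

Since $K$ is homogeneous of degree zero, $w$ is a pocket if and only if $\e w(\cdot/\e)$ is a pocket at scale $\e$. A finite minimum of $(P,\ell)$-pockets is a $(P,\ell)$-pocket. Indeed, at a point where $w=\min_iw_i$ equals $w_j$, every test function touching $w$ from below also touches $w_j$, and $\I w\le\I w_j$.

For an integer $k\ge1$, let $A_k=A_k(P,\ell)$ be the set of $\omega$ for which there is a $(P,\ell)$-pocket with
$$w\ge-k,\qquad w=0\mbox{ outside }\bar B_k,\qquad w\le-1/k\mbox{ in }B_{1/k}.$$
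The existence of such a pocket is a closed condition on $G$ for locally uniform convergence. To see this, take the lower half-relaxed limit of a sequence of pockets. It obeys the same bounds, and near a point where it is negative the approximating contact points carry negative values, so the inequality passes to the limit. Hence $A_k$ is measurable.

The events $A_k$ increase with $k$. We set $A(P,\ell)=\bigcup_kA_k(P,\ell)$, which decreases with $\ell$, and define
$$\bar G(P)=\sup\{\ell\in\R:\PP(A(P,\ell))=1\}.$$
Thus $\PP(A(P,\ell))=1$ if $\ell<\bar G(P)$, and $\PP(A(P,\ell))<1$ if $\ell>\bar G(P)$.

\begin{lema}\label{Gbar}
The function $\bar G$ is finite, locally Lipschitz and admissible. If $a\equiv1$, then $\bar G(P+he)=\bar G(P)+h$.
\end{lema}

\pf{Proof} If $\ell<\inf_{z,\omega}G(z,P)$, a small negative multiple of a smooth cutoff function is a $(P,\ell)$-pocket for every $\omega$. If $\ell>\sup_{z,\omega}G(z,P)$, testing with a constant at a minimum point shows that every pocket is zero. So $\bar G$ is locally bounded.

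Let $h\ge0$. A $(P,\ell)$-pocket is a $(P+he,\ell+C_0^{-1}h)$-pocket, and a $(P+he,\ell)$-pocket is a $(P,\ell-C_0h)$-pocket. This proves (G1). When $a\equiv1$, the same holds with $C_0$ replaced by $1$.

Let $|R|\le L\delta$ and let $w$ be a $(\mu P+R,\ell)$-pocket. By Lemma~\ref{adm}, $w/\mu$ is a $(P,(\ell-C_L\delta)/\mu)$-pocket. Therefore
$$\mu\bar G(P)\ge\bar G(\mu P+R)-C_L\delta,$$
which is (G2).

Finally, let $|P|,|P'|\le L-1$ and $\delta=|P-P'|\le1/2$. Then $P'=\mu P+R$ with $|R|\le L\delta$, so $\bar G(P')\le\bar G(P)+(C_L+|\bar G(P)|)\delta$. Exchanging $P$ and $P'$ gives the Lipschitz bound. \qed

\medskip
By (G1), the identity $\bar G(p,-\bar H(p,\ell))=\ell$ defines a function $\bar H$ with the properties listed in Theorem~\ref{main}. The equation in~\eqref{eff} is $\bar G(\nabla u)-\I u=0$, and Proposition~\ref{comp} applies to it.

\subsection{Pockets above the Effective Level.}
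When $\ell>\bar G(P)$, all continuous pockets vanish on a set of positive density, and the jumps into this set force them to be shallow. This resembles the mechanism of~\cite[Lemma 4.2]{BT}. To handle the time variable we use a differential inequality, as in Silvestre's oscillation lemma~\cite{Si}.

\begin{lema}\label{thick}
Let $\ell>\bar G(P)$. The following holds for almost every $\omega$. If $\e\to0$ along a sequence and $w^\e$ are continuous $(P,\ell)$-pockets at scale $\e$, supported in a fixed ball, then $w^\e\to0$ uniformly.
\end{lema}

\pf{Proof} Write $A=A(P,\ell)$ and $\pi=1-\PP(A)>0$. Let $Z_\e=\{z:\theta_{z/\e}\omega\notin A\}$. If $w^\e(z)<0$, then continuity and stationarity give $\theta_{z/\e}\omega\in A$. Hence $w^\e=0$ on $Z_\e$.

\smallskip
\textsl{Step 1: the time slices of $Z_\e$.} Put
$$\Theta_k(\omega)=k^{-n}\int_{[0,k]^n}\one_{A^c}(\theta_{(y,0)}\omega)\,dy,\qquad\Theta=\limsup_{k\to\infty}\Theta_k.$$
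The function $\Theta$ is invariant under spatial translations. By the ergodic theorem for the spatial action, $\Theta_k\to\Theta$ almost surely, so $\E|\Theta_k-\Theta|\to0$ and $\E\Theta=\pi$. We fix $\omega$ such that~\eqref{erg} holds for $\Theta$ and for all the functions $|\Theta_k-\Theta|$.

For a cube $D\subset\R^n$, let
$$g^\e_D(t)=|D|^{-1}\,|\{x\in D:(x,t)\in Z_\e\}|.$$
This differs from the mean of $\Theta_k(\theta_{(x,t)/\e}\omega)$ over $x\in D$ by $O(k\e)$, uniformly in $t$. So, for every bounded interval $I$ and every $k$,
$$\limsup_{\e\to0}\int_I\big|g_D^\e(t)-\Theta(\theta_{(0,t/\e)}\omega)\big|\,dt\le|I|\,\E|\Theta_k-\Theta|.$$
The left-hand side is therefore zero.

Given $r>0$, cover the spatial projection of the fixed ball by finitely many closed cubes of side $r$, and let $g^\e$ be the minimum of the corresponding functions $g_D^\e$. We deduce that
\begin{equation}\label{slices}
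\int_Ig^\e(t)\,dt\to\pi|I|\quad\mbox{for every bounded interval }I.
\end{equation}

\smallskip
\textsl{Step 2: the differential inequality.} The function $\nu(t)=\min_xw^\e(x,t)$ is continuous. Let $\varphi\in C^1$ touch it from below at $t$. If $\nu(t)=0$, then $\varphi'(t)=0$.

If $\nu(t)=w^\e(x,t)<0$, then $\varphi$ is a test function for $w^\e$ at $z=(x,t)$, and
$$G_\e(z,P)+\frac{\varphi'(t)}{a(z/\e)}\ge\ell+\I w^\e(z).$$
The integrand of $\I w^\e(z)$ is nonnegative. Keeping only the jumps which land in $Z_\e$ and in the cube containing $x$, we get
$$\I w^\e(z)\ge C_0^{-1}(\sqrt n\,r)^{-n-1}\,r^ng^\e(t)\,|\nu(t)|.$$
In both cases,
\begin{equation}\label{ode}
\varphi'(t)\ge-M+c\,r^{-1}g^\e(t)\,|\nu(t)|,
\end{equation}
with constants $M,c>0$ independent of $\e$ and $r$. In particular, $\nu(t)+Mt$ is nondecreasing. Hence $\nu$ is differentiable almost everywhere,~\eqref{ode} holds for $\nu'$ at such points, and $\nu(t)-\nu(s)\ge\int_s^t\nu'$ for $s<t$.

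\smallskip
\textsl{Step 3: conclusion.} Suppose that, along a subsequence, $\min w^\e=\nu(t_\e)\le-d<0$ and $t_\e$ converges. Let $h=d/(2M)$. By monotonicity, $\nu\le-d/2$ on $[t_\e-h,t_\e]$. Therefore
$$0\ge\nu(t_\e)-\nu(t_\e-h)\ge-Mh+\frac{cd}{2r}\int_{t_\e-h}^{t_\e}g^\e(t)\,dt.$$
Since $0\le g^\e\le1$,~\eqref{slices} gives $cd\pi\le2Mr$ in the limit. This is a contradiction, because $r>0$ is arbitrary. \qed

\section{Proof of the Homogenization Results.}\label{secproof}

\subsection{Diffusions of Order One.}
We use perturbed test functions~\cite{Ev} and half-relaxed limits~\cite{BP}.

\pf{Proof of Theorem~\ref{main}} Let $\Omega_0$ be the set of $\omega$ for which, for all rational $(P,\ell)$, the convergence~\eqref{erg} holds for every $\one_{A_k(P,\ell)}$, and the conclusion of Lemma~\ref{thick} holds if $\ell>\bar G(P)$. Then $\PP(\Omega_0)=1$.

Fix $\omega\in\Omega_0$, $u_0$ and $T$. By~\eqref{init}, the functions $u^\e$ are uniformly bounded in $Q_T$, and their upper and lower half-relaxed limits $\overline u,\underline u$ both equal $u_0$ at $t=0$. We will show that $\overline u$ is a subsolution and $\underline u$ a supersolution of $\bar G(\nabla u)-\I u=0$. Proposition~\ref{comp} then gives $\overline u=\underline u$, and the theorem follows.

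\smallskip
\textsl{Step 1: preparation.} Let $\phi\in C_b^2$, and let $\overline u-\phi$ have a global maximum, equal to zero, at $z_0\in Q_T$. We may assume that the maximum is strict, and that $\phi\ge1+\sup_\e\|u^\e\|_{L^\infty(Q_T)}$ outside a compact subset of $Q_T$. Indeed, this is achieved by adding a function of $t$ and a widely dilated function of $x$. The addition leaves $\nabla\phi(z_0)$ unchanged and modifies $\I\phi(z_0)$ as little as we wish. The symmetric reduction applies to minima of $\underline u-\phi$.

In either case, put $L=|\nabla\phi(z_0)|+3$. Given $\delta\in(0,1/2]$, choose a rational $P$ and $r\in(0,1/2)$ such that $\bar B_r(z_0)\subset Q_T$ and
\begin{equation}\label{jets}
|\nabla\phi-P|<\delta,\qquad|\I\phi-\I\phi(z_0)|<\delta\qquad\mbox{in }B_r(z_0).
\end{equation}
Then $|\mu\nabla\phi-P|$ and $|\nabla\phi-\mu P|$ are less than $(L-1)\delta$ in $B_r(z_0)$.

\smallskip
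\textsl{Step 2: $\overline u$ is a subsolution.} There is $d>0$ such that $\mu(u^\e-\phi)\le-d$ in $Q_T\setminus B_r(z_0)$ for all small $\e$. Along a subsequence, the supremum of $u^\e-\phi$ over $B_r(z_0)$ tends to zero.

Take a rational $\ell\in(\bar G(P)-\delta,\bar G(P))$, and set $M=1+|\ell|+\sup_z|G(z,P)|$. Choose $\eta>0$ with $M\eta\le\min\{\delta,d/8\}$, and let $\sigma$ be given by Theorem~\ref{barrier}. Since $\PP(A(P,\ell))=1$, we can fix $k$ such that $\PP(A_k(P,\ell))>1-\sigma$.

Let $\mathcal C$ be the closed unit cube centered at $z_0$, and define
$$Y_\e=\{z:\theta_{z/\e}\omega\in A_k(P,\ell)\},\qquad E=\{z\in\mathcal C:{\rm dist}(z,Y_\e)\ge\e/(2k)\}.$$
The set $E$ is compact and disjoint from $Y_\e$. By~\eqref{erg}, $|E|<\sigma$ for small $\e$.

For each $z'\in Y_\e$ there is a $(P,\ell)$-pocket at scale $\e$ which is at least $-\e k$ everywhere and negative in $B_{\e/k}(z')$. Finitely many of these balls cover the closure of $\mathcal C\setminus E$. Let $w$ be the minimum of the corresponding pockets. It is a pocket at scale $\e$, with $-\e k\le w\le0$ and $w<0$ in $\mathcal C\setminus E$.

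At a point where $w=0$, any test function touching $w$ from below has zero gradient, and $\I w\le0$. Consequently,
\begin{equation}\label{wsuper}
G_\e(z,P+\nabla w)-\I w\ge\ell-M\one_E\quad\mbox{in }\mathcal C,
\end{equation}
and the right-hand side is lsc.

Let $V$ be the barrier of Theorem~\ref{barrier} for the projection of $E$ on $\T$, viewed as a periodic function on $\R^{n+1}$. In case (S), $Y_\e$ is invariant under time translations, and we take $V$ independent of $t$. Put $\psi=\mu\phi+MV$. For small $\e$ in our subsequence we have $M|V|+|w|\le d/4$. Hence $\mu u^\e-w-\psi$ attains its maximum over $Q_T$ at a point $\bar z\in B_r(z_0)$.

Let $h=M\partial_tV(\bar z)$. Then
$$|\nabla\psi(\bar z)-P-he|\le|\mu\nabla\phi(\bar z)-P|+M\eta<L\delta.$$
Also $\iota_{G_\e}(h)=h$, because $h=0$ in case (S) and $a\equiv1$ in case (D). We apply Lemma~\ref{lin} to $u^\e$ and $w$, using~\eqref{wsuper}. As the maximum is global, we obtain
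$$M\partial_tV(\bar z)+\ell-M\one_E(\bar z)\le\mu\I\phi(\bar z)+M\I V(\bar z)+C_L\delta.$$
Since $\LL V\ge\one_E-\eta$, this gives $\ell\le\mu\I\phi(\bar z)+(C_L+1)\delta$. The constant $C_L$ does not depend on $\delta$. Letting $\delta\to0$ and using~\eqref{jets} and the continuity of $\bar G$, we conclude that $\bar G(\nabla\phi(z_0))\le\I\phi(z_0)$.

\smallskip
\textsl{Step 3: $\underline u$ is a supersolution.} Now let $z_0$ be the minimum point of $\underline u-\phi$, and suppose that $\bar G(\nabla\phi(z_0))<\I\phi(z_0)$. For $\delta$ small enough, we can choose a rational $\ell$ with
\begin{equation}\label{level}
\bar G(P)<\ell<\mu^{-1}\big(\I\phi(z_0)-(C_L+1)\delta\big).
\end{equation}
There is $d>0$ such that $u^\e-\phi\ge2d$ in $Q_T\setminus B_r(z_0)$ for all small $\e$. Define
$$w^\e=\mu^{-1}\min\{0,\,u^\e-\phi-2d\},$$
extended by zero outside $Q_T$. This function is continuous and supported in $\bar B_r(z_0)$. Along a subsequence, $\min w^\e\le-d$.

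Let $\psi$ touch $w^\e$ from below at a point $z$ where $w^\e(z)<0$. Then $\phi+\mu\psi+2d$ touches $u^\e$ from below at $z$. Moreover, $u^\e\ge\phi+\mu w^\e+2d$ in $Q_T$, with equality at $z$. Thus
$$G_\e(z,\nabla\phi+\mu\nabla\psi)\ge\I u^\e(z)\ge\I\phi(z)+\mu\I w^\e(z).$$
We have $\nabla\phi+\mu\nabla\psi=\mu(P+\nabla\psi)+R$ with $|R|\le L\delta$. By (G2),~\eqref{jets} and~\eqref{level},
$$G_\e(z,P+\nabla\psi)-\I w^\e(z)\ge\mu^{-1}\big(\I\phi(z)-C_L\delta\big)\ge\ell.$$
So $w^\e$ is a continuous $(P,\ell)$-pocket at scale $\e$, with $\ell>\bar G(P)$. Lemma~\ref{thick} gives $w^\e\to0$ uniformly, which contradicts $\min w^\e\le-d$. \qed

\subsection{Diffusions of Other Orders.}
In this subsection $\I=-(-\Delta)^{\alpha/2}$ and $a\equiv1$. The results of Section~\ref{seclin} remain valid, with $C_\psi r^{2-\alpha}$ in place of $C_\psi r$ in the proof of Lemma~\ref{lin}.

\pf{Proof of Proposition~\ref{orders}} {\bf (i)} The function $H_0(p)=\E H(0,p)$ satisfies (A1) and (A2), so comparison holds for the limit equation. Fix $\omega$ such that~\eqref{erg} holds for $H(0,p,\cdot)$ for every rational $p$. Let $\overline u$, $\phi$ and $z_0$ be as in Step 1 above.

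Take a rational $p$ and $\chi\in C_c^\infty(Q_T)$ equal to $1$ near $z_0$. Put
$$f^\e(z)=\chi(z)\big(H_0(p)-H(z/\e,p)\big),\qquad V^\e(\cdot,t)=\int_0^te^{(t-s)\I}f^\e(\cdot,s)\,ds.$$
Since $\alpha>1$, the heat kernel of $\I$ and its spatial gradient are integrable on $Q_T$. As $f^\e$ is Lipschitz, $V^\e$ is a test function, and $\LL V^\e=f^\e$. The functions $f^\e$ are uniformly bounded, have a common compact support and converge weakly to zero. Hence $V^\e$ and $DV^\e$ tend to zero uniformly.

Along a subsequence, $u^\e-\phi-V^\e$ has a global maximum at $z_\e\to z_0$, where
$$\LL\phi+H_0(p)\le H(z_\e/\e,p)-H(z_\e/\e,D\phi+DV^\e).$$
Letting $\e\to0$ and then $p\to D\phi(z_0)$, we find that $\overline u$ is a subsolution. The argument for $\underline u$ is symmetric, and comparison concludes the proof.

\smallskip
{\bf (ii)} Ziliotto~\cite{Zi} constructs, for $n=2$, a static stationary ergodic Hamiltonian which is uniformly Lipschitz and coercive and has the following property. The solutions $v^\e$ of $\partial_tv+H(x/\e,Dv)=0$ with zero initial datum satisfy, almost surely,
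$$\Delta:=\limsup_{\e\to0}v^\e(0,1)-\liminf_{\e\to0}v^\e(0,1)>0.$$
These functions are Lipschitz uniformly in $\e$, and $|v^\e|\le Ct$. Since $\alpha<1$,
$$|\I v^\e(x,t)|\le C\int_{\R^2}\min\{|y|,t\}\,|y|^{-2-\alpha}\,dy\le Ct^{1-\alpha}.$$
So $v^\e\pm Ct^{2-\alpha}$ are super and subsolutions of the nonlocal problem, and comparison gives $|u^\e-v^\e|\le Ct^{2-\alpha}$. By scaling, $v^\e(0,t)=t\,v^{\e/t}(0,1)$. Therefore
$$\limsup_{\e\to0}u^\e(0,t)-\liminf_{\e\to0}u^\e(0,t)\ge t\Delta-2Ct^{2-\alpha},$$
which is positive for all small $t>0$. \qed

\end{document}
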